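\documentclass[10pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\I{\sqrt{-1}}
\def\eps{\varepsilon}
\def\tO{\widetilde O}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{coro}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Semistability, Lagrangian mean curvature flow,\\ and iterated logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the iterated weight filtration of Haiden, Katzarkov, Kontsevich and Pandit governs the generalized Lagrangian mean curvature flow near the real locus of a Calabi--Yau variety with an ample divisor removed, in every dimension.
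An open set of solutions exists for all time and breaks into special Lagrangians at rates given by iterated logarithms, which can have any depth.
Every other embedded solution in the same Hamiltonian isotopy class has the same asymptotics in the spectral distance for as long as it exists.
In dimension one we prove the conjecture of these authors on curve shortening in a punctured cylinder, for all initial conditions.
\end{abstract}

\tableofcontents

\section{Introduction}

There are two main results in this paper.
The first is a proof of the conjecture of Haiden, Katzarkov, Kontsevich and Pandit on curve shortening in a punctured cylinder \cite[Conjecture 5.1]{HKKP2}.
The second is that the behavior predicted there for curves occurs in every dimension.
Lagrangian mean curvature flow can break a compact Lagrangian into special Lagrangians of equal phase, in infinite time, at rates which involve $\log t,\log\log t,\ldots$ and are given by the iterated weight filtration of \cite{HKKP1}.

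\subsection{Background}

Let $G$ be a finite connected quiver with at least one arrow and no oriented cycles.
Give each vertex a mass $m_i>0$ and each arrow a constant $c_\alpha>0$, and consider the system
\begin{equation}\label{ode}
m_i\dot u_i=\sum_{\alpha:i\to j}c_\alpha e^{u_j-u_i}-\sum_{\alpha:k\to i}c_\alpha e^{u_i-u_k}.
\end{equation}
This is the gradient flow for metrics $e^{u_i}$ on a representation of $G$ with one-dimensional spaces and non-zero maps.
By \cite[Theorem 5.11]{HKKP1} every solution satisfies
\begin{equation}\label{labels}
u_i(t)=\Lambda_i(t)+O(1),\qquad \Lambda_i(t):=\lambda_{i,1}\log t+\lambda_{i,2}\log\log t+\cdots+\lambda_{i,k}\log^{(k)}t,
\end{equation}
where $(\lambda_{i,1},\ldots,\lambda_{i,k})$ is the label of the vertex $i$ in the \textit{iterated weight filtration} of the representation.
The labels depend only on $G$ and the masses.
For instance, $(\lambda_{i,1})_i$ minimizes $\sum m_iv_i^2$ subject to $v_i-v_j\geq 1$ for all arrows $i\to j$.

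The filtration is defined for objects of any abelian category of finite length.
It is expected to describe minimizing flows on semistable objects in general, as part of the program of categorical K\"ahler geometry \cite{HKKP3}.
This was confirmed for bundles on curves in \cite{HKKP2}.
Using the filtration of Ib\'a\~nez N\'u\~nez \cite{IN}, Lam \cite{Lam1,Lam2} has confirmed it for moment map flows, and for the Hermitian--Yang--Mills, Calabi and K\"ahler--Ricci flows in cases where the polystable limit is smooth.

On the other side of mirror symmetry the relevant flow is Lagrangian mean curvature flow \cite{TY,Joyce}.
Here the evidence has been a heuristic calculation for curves in \cite{HKKP2}, and the problem in higher dimension is raised in the introduction of \cite{Lam1}.
Flows converging in infinite time to unions of special Lagrangians of equal phase were found by Su--Tsai--Wood \cite{STW}, and by Lee--Tsai \cite{LT} in the setting of Lotay--Oliveira \cite{LO}.
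In those examples the necks between the pieces shrink to points, and the filtration does not enter the results.
In ours the necks escape to infinity.

\subsection{Curves on a punctured cylinder}

Let $x_i$, $i\in\ZZ/r$, be cyclically ordered points on a circle $S^1=\RR/\ell\ZZ$, and let $m_i$ be the length of $[x_{i-1},x_i]$.
Let $\rho$ be a smooth function on $S^1\times\RR$ which is positive except at the punctures $(x_i,0)$.
There we assume that $\rho=q_i(x-x_i,y)+\text{cubic terms}$, with $q_i$ a positive definite quadratic form, normalized to have determinant one.
The equation studied in \cite{HKKP2} is
\begin{equation}\label{csf}
f_t=\rho(x,f)f_{xx}.
\end{equation}
Let $\epsilon_i$ be the sign of $f(x_i)$.
The conjecture states that \eqref{csf} has an $r$-dimensional center manifold on which $y_i=|f(x_i)|/\pi$ follows
\begin{equation}\label{ysystem}
\frac{\dot y_i}{y_i}=\frac{\epsilon_{i-1}\epsilon_i}{m_i}y_{i-1}-\Big(\frac1{m_i}+\frac1{m_{i+1}}\Big)y_i+\frac{\epsilon_i\epsilon_{i+1}}{m_{i+1}}y_{i+1}
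\end{equation}
up to bounded errors in $\log y_i$.
Let $G$ have vertex set $\ZZ/r$, with an arrow $i\to i+1$ if $\epsilon_i=1$ and $i+1\to i$ if $\epsilon_i=-1$.
Then \eqref{ysystem} is \eqref{ode} written in the variables $y_i=c_ie^{\epsilon_i(u_{i+1}-u_i)}$.
The following combines Theorems~\ref{thm_curves} and~\ref{thm_center}.
It shows that the approximation holds for all solutions, whether or not they lie on the center manifold.

\begin{thmA}
For every smooth initial condition with all $f(x_i)\neq0$, the solution of \eqref{csf} exists for all time, and $\log|f(x_i,t)|-\log y_i(t)$ is bounded for any positive solution $y$ of \eqref{ysystem}.
If the signs are not all equal, then
\[
\log|f(x_i,t)|=\epsilon_i\big(\Lambda_{i+1}(t)-\Lambda_i(t)\big)+O(1).
\]
For each choice of signs there is a forward invariant $r$-dimensional topological manifold in $C^\infty(S^1)$ which attracts all small solutions with these signs exponentially fast.
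If the signs are not all equal, it attracts all solutions with these signs.
\end{thmA}

\subsection{Lagrangians near a real locus}\label{sec_setting}

Let $Y$ be a smooth projective variety of dimension $n$ with a nowhere vanishing holomorphic volume form $\Omega$, both defined over $\RR$.
Let $M$ be a connected component of the real locus.
Take a real section $s$ of an ample real line bundle, and a conjugation invariant Hermitian metric of positive curvature with $|s|<1$.
Put
\[
D=\{s=0\},\qquad X=Y\setminus D,\qquad \psi=-\log|s|,\qquad \lambda=\psi\,d^c\psi,\qquad \omega=d\lambda,
\]
where $d^c\psi=-d\psi\circ J$.
Then $\omega$ is a complete K\"ahler metric on the affine variety $X$.
Transversally to $D$ it is cylindrical, just as $dx\wedge dy/\rho$ is near a puncture.

The \textit{phase} $\theta$ of a Lagrangian $L\subset X$ is the argument of $\Omega|_L$, and $L$ is \textit{special} if $\theta$ is constant.
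We study the flow
\begin{equation}\label{lmcf}
\text{normal velocity of }L_t=J\nabla\theta .
\end{equation}
This is the generalized Lagrangian mean curvature flow \cite{Behrndt}, which decreases the mass $\int_L|\Omega|$.
On the cylinder, with $\omega=dx\wedge dy/\rho$, it reads $f_t=\rho f_{xx}/(1+f_x^2)$, and \eqref{csf} is its approximation for small slopes.
An exact Lagrangian has a \textit{potential} $f$ with $\lambda|_L=-df$.
The flow lifts to potentials, see \eqref{generator}, and these play the role of the logarithm of a metric.

Assume that $s|_M$ vanishes transversally along a non-empty hypersurface $N$, and that each component $N_\alpha$ of $N$ borders two different components of $M\setminus N$.
The components $M_i$ of $M\setminus N$ are non-compact special Lagrangians of phase zero in $X$, with finite masses $m_i=\int_{M_i}|\Omega|$.
Coorienting the $N_\alpha$ gives a quiver $G$ with vertices $M_i$ and arrows $N_\alpha$.
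We fix any coorientation for which $G$ has no oriented cycles, and small disjoint neighborhoods $U_\alpha\subset Y$ of the $N_\alpha$.
The coorientation specifies a way of pushing $M$ off $D$, and our initial conditions are of this kind.
The precise form of the next statement is Theorem~\ref{thm_main}.

\begin{thmB}
There is a non-empty open set of compact exact Lagrangians in $X$, diffeomorphic to $M$, from which the flow \eqref{lmcf} exists for all time and stays embedded.
The solution $L_t$ converges to $\bigcup M_i$, smoothly on compact subsets of $X$.
Over compact subsets of $M_i$ its potential is $\pi\Lambda_i(t)+O(1)$, and for each arrow $\alpha:i\to j$
\[
\log\min_{L_t\cap U_\alpha}|s|=\Lambda_j(t)-\Lambda_i(t)+O(1).
\]
\end{thmB}

\subsection{Other initial conditions}

In dimension $n\geq2$ one cannot expect all solutions to exist forever \cite{Neves}.
Nevertheless the asymptotics are a property of the Hamiltonian isotopy class.
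Let $\gamma$ be the spectral distance of Floer theory, recalled in Section~\ref{sec_spectral}.
The following is contained in Proposition~\ref{prop_mono} and Theorem~\ref{thm_all}.

\begin{thmC}
Let $L_t$ be as in Theorem~B.
Let $L'_t$, $0\leq t<T\leq\infty$, be any embedded solution of \eqref{lmcf} with $L'_0$ Hamiltonian isotopic to $L_0$.
Then $\gamma(L'_t,L_t)$ is non-increasing, and
\[
\gamma(L'_t,L'_0)=\pi\big(\max_i\Lambda_i(t)-\min_i\Lambda_i(t)\big)+O(1)
\]
with a bound which does not depend on $T$.
\end{thmC}

For $n\geq 2$ every oriented tree occurs as $G$, with any ratios of masses (Proposition~\ref{prop_trees}).
This gives iterated logarithms of arbitrary depth.

\begin{coro}
For any $Y$ and $M$ as above with $n\geq2$, and any $k\geq1$, the section $s$ and the coorientation can be chosen so that the solutions in Theorems~B and~C satisfy
\[
\gamma(L_t,L_0)=\pi\big(\log t+\log\log t+\cdots+\log^{(k)}t\big)+O(1).
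\]
\end{coro}

As in \cite{HKKP2}, the form $\Omega$ is not parallel for our metric.
We make no claim about transversally intersecting special Lagrangians in a compact Ricci-flat manifold, which is the setting of the conjecture in \cite{Lam1}.

\subsection{Outline}

The strategy, which we take from \cite{HKKP1}, is to solve the equation up to an error which is integrable in time and then use a monotonicity property.
Section~\ref{sec_model} contains the model computations and an example.
Section~\ref{sec_curves} proves Theorem~A, with the area between two curves as the monotone quantity.
Section~\ref{sec_lag} proves Theorem~B.
Section~\ref{sec_spectral} shows that Floer theory provides monotonicity for arbitrary solutions, and proves Theorem~C and the corollary.

\section{Model computations}\label{sec_model}

This section collects elementary facts about \eqref{ode} and about a single neck, and illustrates Theorem~B.
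Throughout, $c$ and $C$ are positive constants which may change from line to line, and $\asymp$ means comparability up to such constants.

\subsection{The flow on a graph}

Equation \eqref{ode} is the negative gradient flow of $S(u)=\sum_{\alpha:i\to j}c_\alpha e^{u_j-u_i}$ for the metric $\sum m_idu_i^2$.

\begin{lem}\label{lem_ode}
Along any solution of \eqref{ode}, with constants independent of the solution,
\[
|\dot u|\leq CS,\qquad -\dot S\asymp S^2,\qquad |u(t)-u(0)|\leq C\log\frac{S(0)}{S(t)}.
\]
\end{lem}

\begin{proof}
Clearly $|\nabla S|\leq CS$.
As $G$ is acyclic, there is a vector $v$ with $v_i-v_j\geq1$ for all arrows $i\to j$, and then $-dS(v)\geq S$.
So $|\dot u|=|\nabla S|\asymp S$ and $-\dot S=|\nabla S|^2\asymp S^2$.
The last claim follows by integrating $|\dot u|\leq -C\dot S/S$.
\end{proof}

\subsection{A single neck}

On $\CC^*$ write $z=e^{-\psi+\I\vartheta}$ and take $\Omega=dz$, $\lambda=-\psi\,d\vartheta$.
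The metric is the cylinder $|dz/z|^2$.
For $y>0$ the line $z=x+\I y$ is special.
On it $0<\vartheta<\pi$ and $\psi=\log(\sin\vartheta/y)$, so in the cylinder it is a grim reaper curve, and changing $y$ translates it.
If $y=\frac12e^{u_j-u_i}$, then $\int_0^\pi\psi\,d\vartheta=\pi(u_i-u_j)$.
Hence the potential
\begin{equation}\label{neck_pot}
f=\pi u_j+\int_0^\vartheta\log\frac{\sin\sigma}{y}\,d\sigma
\end{equation}
tends to $\pi u_i$ as $x\to-\infty$ and to $\pi u_j$ as $x\to+\infty$.
At fixed $\vartheta$ we have
\begin{equation}\label{neck_gen}
\partial f/\partial u_i=\vartheta,\qquad \partial f/\partial u_j=\pi-\vartheta.
\end{equation}
With $\Xi(\vartheta)=\int_0^\vartheta\sigma\cot\sigma\,d\sigma$, integration by parts gives
\begin{equation}\label{neck_pos}
f=\pi u_j+\vartheta\psi-\Xi(\vartheta)=\pi u_i-(\pi-\vartheta)\psi+\Xi(\pi-\vartheta).
\end{equation}
The induced metric is $dx^2/(x^2+y^2)$, and the Laplacian of $\psi$ with respect to the measure $dx$ is
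\begin{equation}\label{neck_barrier}
\partial_x\big((x^2+y^2)\partial_x\psi\big)=-1.
\end{equation}

One can now see why \eqref{ode} appears.
A neck at height $y$ adds a multiple of $y$ to $\int\mathrm{Im}\,\Omega$ on one side and removes it on the other.
This integral drives the potentials, and $y$ is exponential in their difference.

\subsection{The zig-zag}

Suppose that three nested spheres cut $M$ into four pieces and that $G$ is $1\to2\leftarrow3\to4$.
The labels are computed in \cite[Section 2]{HKKP1}.
By Theorem~B the distance from $L_t$ to $D$ in $Y$ is $\asymp1/t$ near the first and the last sphere.
Near the middle sphere it is comparable to
\[
\frac1t\quad\text{if }m_1m_4<m_2m_3,\qquad
\frac1{t\log t}\quad\text{if }m_1m_4=m_2m_3,\qquad
\frac1{t^{1+\kappa}}\quad\text{if }m_1m_4>m_2m_3,
\]
where $\kappa=\frac{m_4}{m_3+m_4}-\frac{m_2}{m_1+m_2}$.

\section{Curve shortening on the punctured cylinder}\label{sec_curves}

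Here we prove Theorem~A.
The first subsection gives the comparison principle, the second the asymptotics, and the third the center manifold.
Later sections do not depend on this one.

\subsection{Area between two curves}\label{sec_area}

In this subsection $\rho\geq0$ may be any smooth function on $S^1\times\RR$ with finitely many zeros, all non-degenerate.
Call $f\in C^\infty(S^1)$ \textbf{admissible} if its graph contains no zero.
Call two admissible functions \textbf{equivalent} if there is no zero between their graphs.
In that case put
\[
a(f,g)(x)=\int_{g(x)}^{f(x)}\frac{dy}{\rho(x,y)},\qquad A(f,g)=\int_{S^1}|a(f,g)|\,dx.
\]

\begin{lem}\label{lem_area}
(1) If $f$ solves \eqref{csf} and $g$ is a smooth family of functions equivalent to $f$, then for almost all $t$
\[
\frac d{dt}A(f,g)\leq\int_{S^1}|e|\,dx,\qquad e:=\frac{g_t}{\rho(x,g)}-g_{xx}.
\]
(2) Let $f,g$ be equivalent functions with $C^1$ norm at most $B$, let $(x_0,y_0)$ be a zero of $\rho$, and let $I$ be an open interval containing $x_0$.
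Then, with $C=C(\rho,B,I)$,
\[
\Big|\log\frac{f(x_0)-y_0}{g(x_0)-y_0}\Big|\leq C+C\int_I|a(f,g)|\,dx.
\]
\end{lem}

\begin{proof}
(1) The function $a=a(f,g)$ has the sign of $f-g$ and satisfies $a_t=(f-g)_{xx}-e$.
The integral of $\mathrm{sgn}(f-g)(f-g)_{xx}$ over each component of $\{f\neq g\}$ is non-positive.

(2) By symmetry assume $(x_0,y_0)=(0,0)$ and $0<g(0)\leq f(0)$.
For small $c=c(B,I)$ the region $2g(0)<y<f(0)/2$, $|x|<cy$ lies over $I$ and between the graphs.
On it $\rho\leq Cy^2$, so the integral of $1/\rho$ over it is at least a constant times $\log(f(0)/4g(0))$.
\end{proof}

Along a solution, $\max|f|$ and $\max|f_x|$ are non-increasing by the maximum principle.
So is $\int|f_{xx}|$, by the argument of (1) applied to $(f_{xx})_t=(\rho f_{xx})_{xx}$.
Taking $g=f(t_0)$ in (1) gives
\begin{equation}\label{speed}
A\big(f(t),f(t_0)\big)\leq(t-t_0)\int|f_{xx}(t_0)|\,dx\qquad(t\geq t_0).
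\end{equation}
By (2) and the bound on $f_x$, the graph stays away from the zeros of $\rho$ on bounded time intervals.
There the equation is uniformly parabolic, and standard estimates \cite{Lieberman} bound all derivatives.
So \textit{every admissible initial condition has a solution for all $t\geq0$}.

\subsection{Asymptotics}

We return to the function $\rho$ of the introduction.

\begin{theorem}\label{thm_curves}
Let $f$ be a solution of \eqref{csf} with signs $\epsilon_i$, and let $y$ be a positive solution of \eqref{ysystem}.
Then $\log|f(x_i,t)|-\log y_i(t)$ is bounded for $t\geq0$.
If the signs are not all equal, then $f\to0$ uniformly.
\end{theorem}

\begin{proof}
Put $h_i=\pi\epsilon_iy_i$.
Let $g^0$ be the piecewise linear function with $g^0(x_i)=h_i$, and let $\kappa_i$ be the jump of its slope at $x_i$.
Then \eqref{ysystem} says that $\pi\dot h_i=\kappa_i|h_i|$.

If all signs agree, then $\max y_i$ does not increase and $\min y_i$ does not decrease.
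Also $\log|f(x_i,t)|$ is bounded, by Lemma~\ref{lem_area} with the constant solution $g=\epsilon_1$.
This settles that case.

Otherwise $G$ is acyclic, and Lemma~\ref{lem_ode} gives for large $t$
\[
t^{-C}\leq|h_i|\leq C/t,\qquad|\kappa_i|\leq C/t,\qquad|\dot h_i|\leq C|h_i|/t,\qquad|\dot\kappa_i|\leq C/t^2.
\]
We round off the corners of $g^0$.
Define $\phi_i:\RR\to\RR$ by $\phi_i(0)=0$ and
\[
\phi_i'(\xi)=\frac1\pi\int_{-\infty}^\xi\frac{d\sigma}{q_i(\sigma,\epsilon_i)}-1_{\xi>0}.
\]
Since $\det q_i=1$, the integral over $\RR$ is $\pi$, so $|\phi_i'(\xi)|\leq C/(1+|\xi|)$.
Choose cutoff functions $\beta_i$ with disjoint supports and $\beta_i=1$ near $x_i$, and set
\[
g=g^0+\sum_i\beta_i\,\kappa_i|h_i|\,\phi_i\Big(\frac{x-x_i}{|h_i|}\Big).
\]
The corners cancel, so $g$ is smooth.
It is bounded in $C^1$ and $g(x_i)=h_i$.

Where $\beta_i=1$, write $\bar x=x-x_i$ and $R=(\bar x^2+h_i^2)^{1/2}$.
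There
\[
g_{xx}=\frac{\dot h_i}{q_i(\bar x,h_i)},\qquad g=h_i+O(|\bar x|/t),\qquad g_t=\dot h_i+O(|\bar x|/t^2).
\]
Hence $\rho(x,g)\asymp R^2$ and $\rho(x,g)=q_i(\bar x,h_i)(1+O(R+1/t))$, so that
\[
|e|\leq C\Big(\frac{|h_i|}{tR}+\frac{|h_i|}{t^2R^2}+\frac1{t^2R}\Big).
\]
The integral of this in $x$ is $O(t^{-2}\log t)$.
On the rest of the circle $\rho(x,g)\geq c$, and both $g_t$ and $g_{xx}$ are $O(t^{-2}\log t)$.
By Lemma~\ref{lem_area}(1) the area $A(f,g)$ is bounded, and the first claim follows from Lemma~\ref{lem_area}(2).

Finally, $\frac d{dt}\int f_x^2=-2\int\rho f_{xx}^2$.
So along some sequence of times $f$ converges uniformly to a function which is linear between the $x_i$.
This function vanishes at the $x_i$, hence everywhere.
Since $\max|f|$ is non-increasing, $f\to0$.
\end{proof}

\subsection{Center manifold}

\begin{theorem}\label{thm_center}
Fix signs $\epsilon_i$ and a small $\eta>0$.
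There is a subset $\mathcal Z_0\subset C^\infty(S^1)$, homeomorphic to a non-empty open subset of $\RR^r$ and forward invariant under \eqref{csf}, with the following property.
If a solution with these signs satisfies $\max|f|<\eta$ at some time, then its uniform distance to $\mathcal Z_0$ is $O(e^{-ct})$.
\end{theorem}

The proof uses the cone condition from the theory of inertial manifolds \cite{MS,Zelik}.
The equation degenerates at the punctures, and the spectral gap comes from Hardy's inequality.

\begin{proof}
\underline{Cutoff.}
Let $\zeta:\RR\to[-2,2]$ be smooth, equal to the identity on $[-1,1]$, with simple zeros at $0,\pm2$ and no other zeros.
Replace $\rho(x,y)$ by $\rho(x,\eta\zeta(y/\eta))$.
Solutions with $|f|\leq\eta$ are unaffected, and Subsection~\ref{sec_area} still applies.
If $d(x)$ is the distance from $x$ to the nearest $x_i$, then now
\begin{equation}\label{rho_bounds}
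c_0d^2\leq\rho\leq C_0(d^2+\eta^2).
\end{equation}
Constants with subscript $0$ are independent of $\eta$.
Let $I_i$ be the open interval between $0$ and $2\epsilon_i\eta$.
The set
\[
\mathcal K_B=\Big\{f\in C^\infty(S^1)\ \Big|\ f(x_i)\in I_i\text{ for all }i,\ \int|f_{xx}|\leq B\Big\}
\]
is forward invariant and bounded in $C^1$.
For $f,g\in\mathcal K_B$ we have $|a(f,g)|\leq C/d$.

Choose smooth functions $\tau_i$ with sum $1$ such that $\tau_i=\delta_{ij}$ near $x_j$, $|\tau_i'|\leq C_0$, $|\tau_i''|\leq C_0/\eta$, and $\tau_i$ is the piecewise linear interpolation of the $\delta_{ij}$ where $d\geq\eta$.
Fix $B$ so that $\sum h_i\tau_i\in\mathcal K_B$ for all $h\in\prod I_i$.
Fix $g_0\in\mathcal K_B$ and put
\[
\xi_i(f)=\int\tau_i\,a(f,g_0)\,dx .
\]
Let $\mathcal Z$ be the set of values at $t=0$ of solutions $\RR\to\mathcal K_B$.
We show that $\xi:\mathcal Z\to\RR^r$ is a homeomorphism.

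\underline{Surjectivity and properness.}
When $f(x_i)$ is close to an end of $I_i$, the function $f-g_0$ has a fixed sign on a fixed interval around $x_i$.
The rest of the circle contributes a bounded amount to $\xi_i$.
So by Lemma~\ref{lem_area}(2), $\xi_i\to-\infty$ at the lower end of $I_i$ and $\xi_i\to+\infty$ at the upper end, uniformly on $\mathcal K_B$.
By \eqref{speed}, flowing for time $T$ changes $\xi$ by at most $CT$.
Given $\xi^*\in\RR^r$, the Poincar\'e--Miranda theorem therefore gives a solution which starts from some $\sum h_i\tau_i$ at time $-T$ and has $\xi=\xi^*$ at time $0$.
Its values $f(x_i,0)$ lie in a compact subset of $I_i$ independent of $T$.
By \eqref{speed} and Lemma~\ref{lem_area}(2) the same holds on every bounded time interval.
Parabolic estimates give a smoothly convergent subsequence as $T\to\infty$, so $\xi^*\in\xi(\mathcal Z)$.
The same compactness shows that $\xi|_{\mathcal Z}$ is proper.

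\underline{Squeezing.}
Let $B'\geq B$, and let $f,g:[0,T]\to\mathcal K_{B'}$ be solutions with $\xi(f(T))=\xi(g(T))$.
We claim that
\begin{equation}\label{squeeze}
\max|f(T)-g(T)|\leq Ce^{-cT},\qquad C=C(\eta,B').
\end{equation}
The integral of $a(f,g)$ is constant in time and vanishes at time $T$.
So $a(f,g)=v_x$ for a function $v$ of mean zero, and
\[
v_t=(f-g)_x=(bv_x)_x,
\]
where $1/b$ is the mean of $1/\rho$ on the segment from $g(x)$ to $f(x)$.
Thus $b$ satisfies \eqref{rho_bounds}.
Put $\mathcal D(w)=\int bw_x^2$.
Let $\Pi$ be the $L^2$ projection to the span of the $\tau_i'$, and let $\Pi^\perp=1-\Pi$.
Then $\Pi v(T)=0$.

The bounds on $\tau_i''$ and $b$ give $\mathcal D(\Pi v)\leq C_0\eta\|\Pi v\|^2$.
Let $\bar w$ denote the step function of the means of $w$ on the intervals $[x_{i-1},x_i]$.
Hardy's inequality gives $\|w-\bar w\|^2\leq C_0\int d^2w_x^2$.
The $\tau_i'$ differ in $L^2$ by at most $C_0\sqrt\eta$ from a fixed spanning set of the step functions of mean zero.
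Hence $\|\bar w\|\leq C_0\sqrt\eta\,\|w\|$ for $w=\Pi^\perp v$, and so $\mathcal D(\Pi^\perp v)\geq c_0\|\Pi^\perp v\|^2$ for small $\eta$.
For $E=\|\Pi^\perp v\|^2-\|\Pi v\|^2$ and small $\eta$ we obtain
\[
\dot E=-2\mathcal D(\Pi^\perp v)+2\mathcal D(\Pi v)\leq-2c_0E,
\qquad\text{so}\qquad\|v(T)\|^2\leq e^{-2c_0T}E(0).
\]
From $|v_x|\leq C/d$ we get $\|v-\bar v\|\leq C$.
Also $\|\Pi^\perp\bar v\|\leq C_0\sqrt\eta\,\|v\|\leq\|v\|/2$.
Thus $E=2\|\Pi^\perp v\|^2-\|v\|^2\leq C$ at all times.
Finally, if $\max|f-g|=\kappa$, then $|v_x|\geq c\kappa$ on an interval of length $c\kappa$, so $\|v\|^2\geq c\kappa^5$.
This proves \eqref{squeeze}.

\underline{Conclusion.}
Letting $T\to\infty$ in \eqref{squeeze} shows that $\xi|_{\mathcal Z}$ is injective, hence a homeomorphism.
For any solution $f$ in $\mathcal K_{B'}$, compare $f(T)$ with the point of $\mathcal Z$ having the same value of $\xi$.
By \eqref{squeeze} they are exponentially close.
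Now take $\mathcal Z_0=\{f\in\mathcal Z\mid\max|f|<\eta\}$.
\end{proof}

\section{Lagrangian mean curvature flow near a real locus}\label{sec_lag}

In this section we prove Theorem~B.
After fixing conventions, we construct exact Lagrangians $P_u$ indexed by the variables $u$ of \eqref{ode}.
We then correct $P_{u(t)}$ to a solution of the flow up to an integrable error, and show that true solutions stay close to it.

\subsection{Phases and potentials}

For a totally real embedding $\iota$ of an oriented $n$-manifold write $\iota^*\Omega=e^{\I\theta}\mu$, with $\mu$ a positive volume form.
Any variation of $\iota$ has the form $T+JW$ with $T,W$ tangent to the image.
Since $\Omega$ is closed and of type $(n,0)$, Cartan's formula gives
\begin{equation}\label{variation}
\delta\theta=\dv_\mu W+T\theta,\qquad\delta\mu=(\dv_\mu T-W\theta)\,\mu.
\end{equation}
In particular $\frac d{dt}\int\mu=-\int|\nabla\theta|^2\mu$ along \eqref{lmcf}.

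Let $\iota_t$ be Lagrangian embeddings with potentials $f_t$, so that $\iota_t^*\lambda=-df_t$.
Their \textbf{generator} is the function
\begin{equation}\label{generator}
H=\partial_tf_t+\lambda(\partial_t\iota_t).
\end{equation}
It does not depend on the parametrization, and the normal velocity is $J\nabla H$.
So \eqref{lmcf} lifts to the equation $H=\theta$, which is what we mean by the flow from now on.

\subsection{Geometry of the necks}

We use the notation of Subsection~\ref{sec_setting}.
Let $g_0$ be the metric on $Y$ with K\"ahler form $dd^c\psi$.
The metric on $X$ is then $g=d\psi^2+(d^c\psi)^2+\psi g_0$.
On $M$ we integrate and take divergences with respect to the smooth volume form $\mu_0=\Omega|_M$.

Let $\alpha:i\to j$.
The coorientation and $ds$ trivialize the line bundle along $N_\alpha$.
So on $U_\alpha$, taken invariant and tubular, there is a smooth conjugation invariant unit frame $s_0$.
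Put $z=s/s_0=e^{-\psi+\I\vartheta}$.
The function $x=z|_M$ is real, and we choose the sign so that $x<0$ on $M_i$.
Although $z$ need not be holomorphic, $dz$ is complex linear along $D$.
Since $s$ is holomorphic,
\begin{equation}\label{lambda_local}
\lambda=\psi(-d\vartheta+\eta),
\end{equation}
where $\eta$ is a constant multiple of the connection form in the frame $s_0$.
The form $\eta$ is smooth across $D$.
It changes sign under conjugation, so it pulls back to zero on $M$.
The function $z$ and the nearest point projection to $D$ identify $U_\alpha$ with an open subset of $\CC\times D$, in which $M$ corresponds to $\RR\times N_\alpha$.

For $u=(u_i)$ put
\[
y_\alpha=\tfrac12e^{u_j-u_i},\qquad\eps=\max_\alpha y_\alpha,\qquad
\mathcal C(K,\eps_0)=\{u\mid\eps^K<y_\alpha<\eps_0\text{ for all }\alpha\}.
\]
The set $\mathcal C(K,\eps_0)$ is convex, and it is non-empty for large $K$ because $G$ is acyclic.
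In what follows $K$ is arbitrary, $\eps_0$ is small depending on $K$, and $u\in\mathcal C(K,\eps_0)$.
We write $\partial_k=\partial/\partial u_k$.

Fix a small $a>0$ and a cutoff function $\beta\geq0$ supported in $(-3a,3a)$ and equal to $1$ on $[-2a,2a]$.
Define $\iota_u:M\to X$ on the \textbf{collar} $\{|x|<3a\}$ of $N_\alpha$ by
\[
\iota_u(x,q)=(x+\I y_\alpha\beta(x),\,q),\qquad q\in N_\alpha,
\]
and by the inclusion elsewhere.
We regard $\psi$ and $\vartheta\in[0,\pi]$ as functions on $M$ through $\iota_u$.
Note that $\psi\leq K|\log\eps|$.

\underline{Charts.}
Near a point $(z_0,q_0)\in\CC^*\times N_\alpha$ with $R=-\log|z_0|$ large, use the coordinates $\zeta=\log(z/z_0)$ and $\xi$, where $\xi$ is $\sqrt R$ times normal coordinates on $D$ at $q_0$.
On the unit ball of such a chart a smooth $1$-form on $Y$ is $O(R^{-1/2})$ with all derivatives.
Therefore
\begin{equation}\label{flat}
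g=|d\zeta|^2+|d\xi|^2+O(R^{-1/2})\quad\text{with all derivatives}.
\end{equation}
Along $D$ we have $\Omega=dz\wedge\Omega_D$ with $\Omega_D$ a volume form on $D$.
So $z_0^{-1}R^{(n-1)/2}\Omega$ is bounded with all derivatives, and its norm is bounded below.
Since $N_\alpha$ is totally geodesic in $D$, the image of $\iota_u$ in the chart is a piece of a grim reaper times $\RR^{n-1}$.
This gives charts on $M$, with arc length on the grim reaper as one coordinate.
Where $\psi$ is bounded we use finitely many fixed charts.
In these charts $\iota_u$ has bounded derivatives of all orders, including derivatives in $u$.
Its image has a tubular neighborhood of uniform width, because the grim reaper has width $\pi$ and the cylinder has circumference $2\pi$.

All norms below refer to these charts.
A family depending on $u$ is \textbf{bounded} if it is bounded together with each of its derivatives in the chart coordinates and in $u$.
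It is $\tO(\eps^m)$ if it and each such derivative are bounded by $C\eps^m|\log\eps|^C$, with $C$ depending on the derivative.
In particular, a function or form on $M$ which depends smoothly on $y=(y_\alpha)$ near $0$ in the ordinary sense, and vanishes to order $m$ at $y=0$, is $\tO(\eps^m)$.

Define a partition of unity $\chi_k$ on $M$ as follows.
On the collar of $\alpha:i\to j$ let $\chi_i=\vartheta/\pi$ and $\chi_j=1-\vartheta/\pi$.
Outside the collars let $\chi_k$ be the indicator function $1_{M_k}$.
The $\chi_k$ are bounded.
On a collar, $|\chi_k-1_{M_k}|$ and $|\nabla\chi_k|$ are at most $Cy_\alpha(x^2+y_\alpha^2)^{-1/2}$, where $\nabla$ is the gradient for $\iota_u^*g$.
Hence
\begin{equation}\label{chi_small}
\int_M\big(|\chi_k-1_{M_k}|+|\nabla\chi_k|\big)\mu_0\leq C\eps|\log\eps|.
\end{equation}

\begin{lem}\label{lem_first}
(1) There are functions $f_u$ on $M$, given by \eqref{neck_pot} where $|x|\leq a$ and equal to $\pi u_k+\tO(\eps)$ on the rest of $M_k$, such that
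\[
\iota_u^*\lambda+df_u=\tO(\eps),\qquad\partial_kf_u+\lambda(\partial_k\iota_u)=\pi\chi_k+\tO(\eps).
\]
(2) The phase and volume form of $\iota_u$ are $\dv V+\tO(\eps^2)$ and $(1+\tO(\eps))\mu_0$.
Here $V=\sum y_\alpha V_\alpha$, and $V_\alpha$ is a fixed smooth vector field supported in the collar of $N_\alpha$, with flux $\nu_\alpha>0$ through $N_\alpha$ in the direction of $\alpha$.
\end{lem}

\begin{proof}
(1) By \eqref{neck_pos}, on $a\leq|x|\leq2a$ the function \eqref{neck_pot} differs from $\pi u_i$ or $\pi u_j$ by $\tO(\eps)$.
Cut off this difference there, and extend by the constants $\pi u_k$.
Where $|x|\leq a$ the two identities follow from \eqref{neck_gen} and \eqref{lambda_local}, as $\iota_u^*\eta$ and $\eta(\partial_k\iota_u)$ are $\tO(\eps)$.
Elsewhere they follow from $\lambda|_M=0$.

(2) As a map to $Y$, $\iota_u$ depends smoothly on $y$ and is the inclusion at $y=0$.
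There its derivative in $y_\alpha$ changes sign under conjugation, so it equals $JV_\alpha$ with $V_\alpha$ tangent to $M$.
Now apply \eqref{variation}.
Along $N_\alpha$ we have $dz(JV_\alpha)=\I$, hence $dx(V_\alpha)=1$, so the flux is positive.
\end{proof}

\subsection{Exact Lagrangians}

We now make $\iota_u$ exactly Lagrangian and construct a Weinstein neighborhood at the same time.
Let $\Delta_u=\dv\nabla$.
This operator is bounded and uniformly elliptic.

\begin{lem}\label{lem_weinstein}
There are a bounded family of embeddings $\Phi_u$ into $X$ of a disc bundle of fixed radius in $T^*M$, and functions $F_u$ with $\Phi_u^*\lambda=-p\,dq-dF_u$, such that the following hold.
\begin{enumerate}
\item On the zero section $\Phi_u=\iota_u+\tO(\eps)$ and $F_u=f_u+\tO(\eps)$.
\item The function $H_k=\partial_kF_u+\lambda(\partial_k\Phi_u)$ is $\tO(1)$, and on the zero section it is $\pi\chi_k+\tO(\eps)$.
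\item Let $\Theta_u[v]$ be the phase of $\Phi_u\circ dv$.
Then $\Theta_u[0]=\dv(V+W)+\tO(\eps^2)$ for a vector field $W=\tO(\eps)$, and the linearization of $\Theta_u$ at $0$ is $\Delta_u+\tO(\eps)$.
\end{enumerate}
\end{lem}

\begin{proof}
We follow Moser's argument and keep track of the bounds.
By Lemma~\ref{lem_first}, $\iota_u^*\omega=\tO(\eps)$.
So $\Psi(q,p)=\exp_{\iota_u(q)}(J\,d\iota_u(p^\sharp))$ is a bounded family of embeddings of a disc bundle of fixed radius.
Put $\tau=\Psi^*\lambda+p\,dq$.
At points of the zero section, $d\tau$ is $\tO(\eps)$ on the whole tangent space.
If $\mathcal I$ is the homotopy operator of fiberwise scaling, then
\[
\tau=-d(f_u-\mathcal I\tau)+\Gamma,\qquad\Gamma=(\iota_u^*\lambda+df_u)+\mathcal I\,d\tau,
\]
where objects on $M$ are pulled back to $T^*M$.
The form $\Gamma$ is bounded, and along the zero section it is $\tO(\eps)$ together with its first derivatives.

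Put $\lambda_\sigma=-p\,dq+\sigma\Gamma$ for $0\leq\sigma\leq1$.
On a smaller disc bundle of fixed radius the forms $d\lambda_\sigma$ are uniformly non-degenerate.
Define $Z_\sigma$ by $d\lambda_\sigma(Z_\sigma,\cdot)=-\Gamma$.
This field is bounded and has size at most $\tO(\eps)+C|p|^2$.
After shrinking the radius again, its flow $\phi_\sigma$ exists up to $\sigma=1$, is bounded, and moves the zero section by $\tO(\eps)$.
The required identity holds with
\[
\Phi_u=\Psi\circ\phi_1,\qquad F_u=(f_u-\mathcal I\tau)\circ\phi_1-\int_0^1\lambda_\sigma(Z_\sigma)\circ\phi_\sigma\,d\sigma.
\]
Since $\lambda$ and the derivatives of $f_u$ are $\tO(1)$, statements 1 and 2 follow from Lemma~\ref{lem_first}(1).

On the zero section write $\Phi_u=\exp_{\iota_u}(T+JW)$ with $T,W=\tO(\eps)$.
Near the Lagrangian planes the phase is a function of the tangent plane with uniformly bounded derivatives.
So Taylor's formula, \eqref{variation} and Lemma~\ref{lem_first}(2) give the expression for $\Theta_u[0]$.
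The linearization is given by \eqref{variation} for the embedding $\Phi_u|_M$.
Its metric and volume form agree with $\iota_u^*g$ and $\mu_0$ up to relative errors $\tO(\eps)$, and its phase is $\tO(\eps)$.
This proves statement 3.
\end{proof}

Let $P_u=\Phi_u(M)$, with potential $F_u|_M$.
The \textbf{graph} of $v$ over $P_u$ is $\Phi_u\circ dv$, with potential $v+F_u\circ dv$.
If $u$ and $v$ depend on $t$, its generator is $\partial_tv+\sum\dot u_kH_k\circ dv$, because $p\,dq$ vanishes on vertical vectors.
So the flow becomes the scalar equation
\begin{equation}\label{scalar}
\partial_tv=\Theta_u[v]-\sum_k\dot u_k\,H_k\circ dv.
\end{equation}
Its right hand side involves the first two derivatives of $v$, but not $v$ itself.

\subsection{Approximate solution}

By \eqref{neck_barrier} and \eqref{flat}, $\Delta_u\psi=-1+O(\psi^{-1/2})$ on the collars.
So we can fix a small $a_1>0$ such that
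\begin{equation}\label{barrier}
\Delta_u\psi\leq-\tfrac12\qquad\text{where }|x|\leq a_1.
\end{equation}
Let $M^\circ$ be the complement of the sets $\{|x|<a_1\}$, a fixed compact subset of $M\setminus N$.
Fix points $o_k\in M_k$ outside the closures of the collars.

\begin{lem}\label{lem_linear}
For every $h\in C^\infty(M)$ there are a unique $w\in C^\infty(M)$ and unique numbers $b_k$ with
\[
\Delta_uw+h=\sum_kb_k\chi_k,\qquad w(o_k)=0\text{ for all }k.
\]
They satisfy $|b|\leq C\sup|h|$ and $|w|\leq C\psi\sup|h|$.
\end{lem}

\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the estimate.
By \eqref{barrier} and the maximum principle,
\[
|w|\leq\sup_{M^\circ}|w|+2\psi\big(\max|b_k|+\sup|h|\big).
\]
It remains to bound $\sup_{M^\circ}|w|+|b|$ by $C\sup|h|$ for small $\eps$.
If this fails, there is a sequence with $\eps\to0$, $\sup|h|\to0$ and $\sup_{M^\circ}|w|+|b|=1$.
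By elliptic estimates a subsequence converges in $C^1$ on compact subsets of $M\setminus N$.
The limit satisfies $\dv\nabla w=b_k$ on $M_k$, for the metric $g|_{M_k}$, and $|w|\leq C\psi$.
Interior estimates give $|\nabla w|\leq C\psi$ as well.

Take cutoff functions on $M_k$ which change from $0$ to $1$ on $\sigma\leq|x|\leq2\sigma$.
Their gradients are bounded, and on this region $\psi=O(|\log\sigma|)$ while the volume is $O(\sigma)$.
Letting $\sigma\to0$, we may integrate by parts against $1$ and against $w$ without boundary terms.
The first gives $b_km_k=0$, and the second then gives $\nabla w=0$.
So $w=0$ and $b=0$, a contradiction.
\end{proof}

From now on $u(t)$ solves \eqref{ode} with $c_\alpha=\nu_\alpha/2\pi$.
By the divergence theorem this means that
\begin{equation}\label{ode_flux}
\pi m_i\dot u_i=\int_{M_i}\dv V\,\mu_0.
\end{equation}
We have $S\asymp\eps$.
By Lemma~\ref{lem_ode}, a solution starting in $\mathcal C(K,\eps_0)$ stays in $\mathcal C(K',C\eps_0)$, with $K'$ depending only on $K$.
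So the estimates above hold along the whole solution.
Also, since $-\dot S\asymp S^2$, the time integral of any $\tO(\eps^2)$ quantity is at most $C\eps_0^{1/2}$.

\begin{prop}\label{prop_approx}
There are functions $w_u=\tO(\eps)$ such that $w(t)=w_{u(t)}$ solves \eqref{scalar} up to an error $\tO(\eps^2)$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem_linear} with $h=\dv(V+W)=\tO(\eps)$.
Schauder estimates bound the derivatives of $w_u$ in the charts.
Differentiating the equation in $u$ and applying the lemma again bounds the derivatives in $u$.
Thus $w_u$ and $b$ are $\tO(\eps)$, and Lemma~\ref{lem_weinstein} gives
\[
\Theta_u[w_u]=\sum_kb_k\chi_k+\tO(\eps^2).
\]
To find $b_i$, multiply the equation for $w_u$ by $\chi_i$ and integrate:
\[
\sum_kb_k\int\chi_i\chi_k\,\mu_0=\int\chi_i\dv V\,\mu_0-\int\langle\nabla w_u+W,\nabla\chi_i\rangle\,\mu_0.
\]
By \eqref{chi_small}, which also holds for derivatives in $u$, this says that $m_ib_i=\int_{M_i}\dv V\mu_0+\tO(\eps^2)$.
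By \eqref{ode_flux}, $b_i=\pi\dot u_i+\tO(\eps^2)$.
On the other hand $\dot u=\tO(\eps)$, so
\[
\partial_tw=\tO(\eps^2),\qquad\sum_k\dot u_kH_k\circ dw=\pi\sum_k\dot u_k\chi_k+\tO(\eps^2).\qedhere
\]
\end{proof}

\subsection{Long-time existence and asymptotics}

\begin{theorem}\label{thm_main}
For every $K$ there are $\eps_0,\delta>0$ with the following property.
Let $u(0)\in\mathcal C(K,\eps_0)$, and let $v_0$ be a smooth function with $\|v_0\|_{C^3}<\delta$.
Then the flow starting from the graph of $v_0$ over $P_{u(0)}$ exists for all time.
It is the graph over $P_{u(t)}$ of a function $v(t)$ which is bounded in $C^2$, uniformly in $t$.
Moreover $dv(t)\to0$ smoothly on compact subsets of $M\setminus N$.
\end{theorem}

\begin{proof}
\underline{Existence.}
Fix a small $\delta_0>0$.
When the first two derivatives of $v$ are at most $2\delta_0$, the right hand side of \eqref{scalar} is uniformly elliptic, and it is smooth in all its arguments with uniform bounds.
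In particular a solution exists for a short time, and it continues as long as its parabolic H\"older norm $C^{2,1/2}$ stays below $2\delta_0$ \cite{Lieberman}.

Put $\tilde v=v-w$, and suppose that this norm of $\tilde v$ on $M\times[0,T]$ is at most $\delta_0$.
Subtracting the equations for $v$ and $w$ gives
\[
\partial_t\tilde v=\mathcal A_t\tilde v+e,\qquad e=\tO(\eps^2).
\]
Here $\mathcal A_t$ is a uniformly elliptic linear operator with uniformly H\"older coefficients and no term of order zero.
By the maximum principle,
\[
\sup|\tilde v|\leq\sup|\tilde v(0)|+\int_0^\infty\sup_M|e|\,dt\leq C(\delta+\eps_0^{1/2}).
\]
Apply Schauder estimates in the charts, on time intervals of length at most one.
They bound the H\"older norm of $\tilde v$ by $C(\delta+\eps_0^{1/2})$, with $C$ independent of $T$.
For small $\delta$ and $\eps_0$ this is less than $\delta_0/2$.
By continuity the bound holds, and the solution exists, for all time.

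\underline{Convergence.}
All higher derivatives of $v$ are bounded for $t\geq1$.
The construction of $\Phi_u$ is local, so over compact subsets of $M\setminus N$ the maps $\Phi_{u(t)}$ converge to a Weinstein neighborhood of $M\setminus N$.
Let $\Theta_\infty$ be its phase operator, so that $\Theta_\infty[0]=0$.
For any $t_l\to\infty$, a subsequence of $v(t_l+\cdot)$ converges to a bounded solution $v_\infty$ of $\partial_tv_\infty=\Theta_\infty[v_\infty]$ on $M_k\times\RR$.
We have to show that it is constant.

Since $\int_0^\infty\int|\nabla\theta|^2\mu\,dt$ is finite, $\Theta_\infty[v_\infty]$ is constant on $M_k$ at each time.
So $dv_\infty$ is independent of time, and then so is $\Theta_\infty[v_\infty]$.
As $v_\infty$ is bounded, $\Theta_\infty[v_\infty]=0$.
Hence $\mathcal Av_\infty=0$ for a linear operator $\mathcal A$ with no term of order zero, whose coefficients are within $C\delta_0$ of those of $\dv\nabla$.
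For small $\delta_0$, \eqref{barrier} gives $\mathcal A\psi<0$ outside $M^\circ$.
The function $\psi$ is proper on $M_k$, so for each $\kappa>0$ the maximum of $v_\infty-\kappa\psi$ is attained, and is attained in $M^\circ$.
Letting $\kappa\to0$ shows that $v_\infty$ attains its maximum.
By the strong maximum principle it is constant.
\end{proof}

\begin{proof}[Proof of Theorem B]
The graphs in Theorem~\ref{thm_main} form a neighborhood of $P_{u(0)}$ among exact Lagrangians.
The solutions are embedded and converge to $\bigcup M_i$.
Their potential $v+F_u\circ dv$ is $\pi u_i(t)+O(1)$ over compact subsets of $M_i$.
The map $\Phi_u\circ dv$ is uniformly close to $\iota_u$ for the metric $g$, and $|d\psi|_g\leq1$.
So the minimum of $|s|$ on $L_t\cap U_\alpha$ is comparable to $y_\alpha$.
Now apply \eqref{labels}.
\end{proof}

\section{Monotonicity and spectral asymptotics}\label{sec_spectral}

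For quiver representations, all solutions have the same asymptotics because the flow preserves the partial order on metrics \cite[Proposition 5.4]{HKKP1}.
In this section we prove the corresponding fact for Lagrangians which need not be graphs over each other.
We then deduce Theorem~C and construct examples of arbitrary depth.

\subsection{Monotonicity}

In this subsection $X$ can be any complex manifold with a nowhere vanishing holomorphic volume form and with $\lambda=d^c\varphi$, for an exhausting strictly plurisubharmonic function $\varphi$.
In our case $\varphi=\psi^2/2$.
A \textbf{brane} is a closed connected embedded exact Lagrangian with a potential $f$ and a real-valued phase $\theta$.
Two branes are \textbf{isotopic} if they are joined by a smooth family of branes.
A Hamiltonian isotopy of the underlying Lagrangian lifts to such a family.

Let $L,L'$ be isotopic branes.
The \textbf{action} of $p\in L\cap L'$ is $f'(p)-f(p)$.
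If the intersection is transverse, there are unitary coordinates in which $T_pL=\RR^n$ and $T_pL'=\bigoplus_l e^{\I\phi_l}\RR$ with $0<\phi_l<\pi$.
The \textbf{degree} of $p$ is then
\begin{equation}\label{degree}
\frac1\pi\Big(\phi_1+\cdots+\phi_n+\theta(p)-\theta'(p)\Big).
\end{equation}
If $L'$ is the graph of a Morse function over $L$, these are the critical value and the Morse index.
For transverse $L,L'$ the Floer complex over $\ZZ/2$ is graded by degree \cite{Seidel} and filtered by action, and its homology is $H_*(L;\ZZ/2)$.
Let $c(L',L)$ be the lowest action level at which the non-zero class of degree $n$ is represented.
We use the following standard properties of this spectral invariant \cite{Viterbo,Oh,Leclercq,KS}.
\begin{itemize}
\item \textbf{Continuity}: $c$ extends to all isotopic pairs. An isotopy of either argument with generator $H_t$ changes it by at most $\int\sup|H_t|\,dt$.
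\item \textbf{Spectrality}: $c(L',L)$ is the action of an intersection point, which has degree $n$ if the pair is transverse.
\item \textbf{Triangle inequality}: $c(L'',L)\leq c(L'',L')+c(L',L)$.
\item \textbf{Graphs}: if $L'$ is the graph of $v$ in a Weinstein neighborhood of $L$, then $c(L',L)=\max v$.
\end{itemize}
The \textbf{spectral distance} is $\gamma(L',L)=c(L',L)+c(L,L')$.
It does not depend on the potentials.
The relation $c(L',L)\leq0$ takes the place of the order on metrics.

\begin{prop}[Monotonicity]\label{prop_mono}
If $L_t$ and $L'_t$ are isotopic branes which evolve by the flow, then $c(L'_t,L_t)$ is non-increasing.
Hence so is $\gamma(L'_t,L_t)$.
\end{prop}

The proof is a parabolic form of the index argument of Thomas--Yau \cite{TY} for uniqueness of special Lagrangians.
Joyce \cite{Joyce} uses the same relation between degrees and phases to follow the areas of holomorphic curves along the flow.

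\begin{proof}
Work on a compact time interval and fix $\kappa>0$.
Choose finitely many Hamiltonians whose vector fields span $TX$ along all the $L'_t$.
Move the family $L'_t$ by the time-one flow of a small linear combination of them.
By the theorems of Sard and Fubini, for almost every combination the new family is transverse to $L_t$ for almost all $t$.
If the combination is small enough, its generator and phase satisfy $|H'-\theta'|\leq\kappa$.

Near a transverse time the intersection points move smoothly.
By \eqref{generator} the action of such a point $p$ has derivative $H'(p)-\theta(p)$.
If $p$ has degree $n$, then $\theta'(p)<\theta(p)$ by \eqref{degree}, so this derivative is at most $\kappa$.
The function $c(L'_t,L_t)$ is Lipschitz, and near a transverse time it always equals one of these finitely many actions.
So its derivative is at most $\kappa$ almost everywhere.
Integrate, and let $\kappa$ and the perturbation tend to zero.
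\end{proof}

\subsection{Asymptotics of arbitrary solutions}

The branes $P_u$ are all isotopic, since $\mathcal C(K,\eps_0)$ is convex.
The next lemma shows that the spectral invariant detects $u$ up to a bounded error.

\begin{lem}\label{lem_isometry}
For every $K$ and small $\eps_0$ we have, uniformly for $u,u'\in\mathcal C(K,\eps_0)$,
\[
c(P_{u'},P_u)=\pi\max_i(u'_i-u_i)+O(1).
\]
\end{lem}

\begin{proof}
We first locate the actions.
By Lemmas~\ref{lem_first} and~\ref{lem_weinstein}, the potential of $P_u$ is known up to $\tO(\eps)$.
Near $N_\alpha$ it is the first expression in \eqref{neck_pos} where $\vartheta\leq\pi/2$, and the second where $\vartheta>\pi/2$.
At the remaining points near $M_k$ it is $\pi u_k$.
In each case it is $\pi u_k$ plus a function on $X$ which does not depend on $u$, and $k$ is determined by the point.
This function cancels in the action.
So every action of the pair $(P_{u'},P_u)$ is within $\kappa$ of one of the numbers $\pi(u'_i-u_i)$, where $\kappa\to0$ as $\eps_0\to0$.

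Let $k$ be an index at which $u'_i-u_i$ is maximal, and let $e_k$ be the corresponding basis vector.
For a small fixed $\sigma>0$ consider the path
\[
u^\tau=u+\sigma e_k+\tau(u'-u),\qquad0\leq\tau\leq1.
\]
It lies in $\mathcal C(2K,2\eps_0)$, where the same estimates hold.
We take $\eps_0$ so small that $\kappa<\sigma$.
As $\Phi_u$ is a bounded family, $P_{u^0}$ is the graph of a function $v$ over $P_u$ if $\sigma$ is small.
Near $o_k$ both Lagrangians coincide with $M$, and $v(o_k)=\pi\sigma$.
So $c(P_{u^0},P_u)\geq\pi\sigma$.

For all $\tau$ the number $\pi(u^\tau_k-u_k)$ exceeds the other $\pi(u^\tau_i-u_i)$ by at least $\pi\sigma>2\kappa$.
By spectrality, $c(P_{u^\tau},P_u)$ is within $\kappa$ of this largest number at $\tau=0$.
By continuity it stays so up to $\tau=1$.
Passing from $u^1=u'+\sigma e_k$ to $u'$ changes $c$ by a bounded amount, because the generators $\pi\chi_k+\tO(\eps)$ are bounded.
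\end{proof}

\begin{theorem}\label{thm_all}
Let $u(t)$ be as in Theorem~\ref{thm_main}, with $\eps_0$ small enough.
Let $L'_t$, $0\leq t<T\leq\infty$, be branes evolving by the flow, with $L'_0$ isotopic to $P_{u(0)}$.
There is a constant $C$, independent of $T$, such that
\[
c(L'_t,P_{u(t)})\leq C,\qquad c(P_{u(t)},L'_t)\leq C,
\]
and
\[
\Big|\gamma(L'_t,L'_0)-\pi\big(\max_iu_i(t)-\min_iu_i(t)\big)\Big|\leq C.
\]
\end{theorem}

\begin{proof}
Let $L_t$ be a solution given by Theorem~\ref{thm_main}.
It is the graph of a uniformly bounded function over $P_{u(t)}$, so $c(L_t,P_{u(t)})$ and $c(P_{u(t)},L_t)$ are bounded.
By Proposition~\ref{prop_mono}, $c(L'_t,L_t)$ and $c(L_t,L'_t)$ are at most their initial values.
The triangle inequality gives the first two bounds.
It follows that $\gamma(L'_t,L'_0)=\gamma(P_{u(t)},P_{u(0)})+O(1)$, and Lemma~\ref{lem_isometry} gives the third.
\end{proof}

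Together with \eqref{labels} this proves Theorem~C.
By Lemma~\ref{lem_isometry} the first two bounds determine $u(t)$ up to $O(1)$.
So the whole filtration, and not only its extreme labels, can be recovered from any embedded solution in the class which exists for all time.

\subsection{Arbitrary depth}

\begin{prop}\label{prop_trees}
Let $Y$ and $M$ be given, with $n\geq2$.
Let $G$ be an oriented tree with at least one arrow, and with masses $m_i>0$ whose sum is $\int_M|\Omega|$.
Then $G$ and the $m_i$ arise from a section $s$ as in Subsection~\ref{sec_setting}.
\end{prop}

\begin{proof}
Choose a root of $G$ and nest balls in $M$ accordingly.
Their boundaries are disjoint spheres $N_\alpha$ whose complement has dual graph $G$.
By Moser's theorem on volume forms we may assume that the components have volumes $m_i$.
Since a tree is bipartite, $\bigcup N_\alpha$ is the transverse zero set of a smooth function $h$.
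Choose $h_\alpha$ supported near $N_\alpha$ and positive on it.
Consider the map which sends small numbers $(\tau_\alpha)$ to the volumes of the components of $\{h+\sum\tau_\alpha h_\alpha\neq0\}$.
Varying $\tau_\alpha$ transfers volume across $N_\alpha$ at a non-zero rate.
As $G$ is a tree, the map is a local diffeomorphism onto the hyperplane of fixed total volume.
So $(m_i)$ stays in its image when $h$ and the $h_\alpha$ are changed slightly in $C^2$.

Embed $Y$ in a projective space over $\RR$, with homogeneous coordinates $x_j$.
The functions $Q/(\sum x_j^2)^l$, with $Q$ a real form of degree $2l$ and $l$ arbitrary, are dense in $C^2(M)$ by the Weierstrass theorem.
Approximate $h$ and the $h_\alpha$ by such functions with a common $l$.
A suitable linear combination of the numerators is a real section $s$ of $\mathcal O(2l)$ with the required graph and masses.
Use the Fubini--Study metric and rescale $s$ so that $|s|<1$.
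\end{proof}

\begin{proof}[Proof of the corollary]
Take the tree $G^{(k)}$ of \cite[Section 4.5]{HKKP1}, with equal masses.
Here $G^{(0)}$ is a point, and $G^{(k)}$ has vertices $(i,0),(i,1)$ for each vertex $i$ of $G^{(k-1)}$.
Its arrows are $(i,0)\to(i,1)$, and $(i,0)\to(j,1)$ for each arrow $i\to j$.
It is shown there that the first labels of $(i,0)$ and $(i,1)$ are $\frac12$ and $-\frac12$, and that the refinement is given by the filtration for $G^{(k-1)}$.
So the $\Lambda_i$ are the $2^k$ functions $\frac12(\pm\log t\pm\cdots\pm\log^{(k)}t)$, and Theorem~C gives the formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Behrndt} T.~Behrndt, \textit{Generalized Lagrangian mean curvature flow in K\"ahler manifolds that are almost Einstein}, arXiv:0812.4256.

\bibitem{HKKP1} F.~Haiden, L.~Katzarkov, M.~Kontsevich, P.~Pandit, \textit{Semistability, modular lattices, and iterated logarithms}, J. Differential Geom. 123 (2023), arXiv:1706.01073.

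\bibitem{HKKP2} F.~Haiden, L.~Katzarkov, M.~Kontsevich, P.~Pandit, \textit{Iterated logarithms and gradient flows}, arXiv:1802.04123.

\bibitem{HKKP3} F.~Haiden, L.~Katzarkov, M.~Kontsevich, P.~Pandit, \textit{Towards categorical K\"ahler geometry}, arXiv:2609.00978.

\bibitem{IN} A.~Ib\'a\~nez N\'u\~nez, \textit{Refined Harder--Narasimhan filtrations in moduli theory}, arXiv:2311.18050.

\bibitem{Joyce} D.~Joyce, \textit{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015).

\bibitem{KS} A.~Kislev, E.~Shelukhin, \textit{Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021).

\bibitem{Lam1} S.~T.~Lam, \textit{Semistability and asymptotics of geometric flows}, arXiv:2606.09235.

\bibitem{Lam2} S.~T.~Lam, \textit{Complete asymptotics of the K\"ahler--Ricci flow on K-semistable Fano manifolds}, arXiv:2612.13494.

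\bibitem{Leclercq} R.~Leclercq, \textit{Spectral invariants in Lagrangian Floer theory}, J. Mod. Dyn. 2 (2008).

\bibitem{LT} P.-H.~Lee, C.-J.~Tsai, \textit{Infinite-time singularities with vanishing mean curvature for Lagrangian mean curvature flow in Gibbons--Hawking spaces}, arXiv:2606.28767.

\bibitem{Lieberman} G.~M.~Lieberman, \textit{Second order parabolic differential equations}, World Scientific, 1996.

\bibitem{LO} J.~D.~Lotay, G.~Oliveira, \textit{Special Lagrangians, Lagrangian mean curvature flow and the Gibbons--Hawking ansatz}, J. Differential Geom. 126 (2024).

\bibitem{MS} J.~Mallet-Paret, G.~R.~Sell, \textit{Inertial manifolds for reaction diffusion equations in higher space dimensions}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Neves} A.~Neves, \textit{Finite time singularities for Lagrangian mean curvature flow}, Ann. of Math. 177 (2013).

\bibitem{Oh} Y.-G.~Oh, \textit{Symplectic topology as the geometry of action functional I}, J. Differential Geom. 46 (1997).

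\bibitem{Seidel} P.~Seidel, \textit{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000).

\bibitem{STW} W.-B.~Su, C.-J.~Tsai, A.~Wood, \textit{Infinite-time singularities of the Lagrangian mean curvature flow}, arXiv:2401.02228.

\bibitem{TY} R.~P.~Thomas, S.-T.~Yau, \textit{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. 10 (2002).

\bibitem{Viterbo} C.~Viterbo, \textit{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992).

\bibitem{Zelik} S.~Zelik, \textit{Inertial manifolds and finite-dimensional reduction for dissipative PDEs}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014).

\end{thebibliography}

\end{document}
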